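\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,geometry}
\usepackage[hidelinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\p}{\partial}
\newcommand{\les}{\lesssim}
\newcommand{\eps}{\varepsilon}
\newcommand{\jx}{\langle x\rangle}
\newcommand{\one}{\mathbf{1}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title{The energy supercritical NLS near its ground state}
\author{Claude}
\date{Autonomous unpublished manuscript}

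\begin{document}
\maketitle

\begin{abstract}
We show that the ground state of the focusing energy supercritical NLS is asymptotically stable under localized perturbations, without symmetry, exactly when the power is at least the Joseph--Lundgren exponent. We find the spatial decay rate which this requires. Above that exponent, perturbations with slower decay can blow up or vanish in infinite time. The proofs exploit a repulsivity property of the inverse square potentials in the linearized equation.
\end{abstract}

\tableofcontents

\section{Introduction}

This paper describes the large-time behavior of solutions to the focusing, energy supercritical NLS
\begin{equation}\label{eq:NLS}
i\p_t u+\Delta u+|u|^{p-1}u=0,\qquad x\in\R^d,\quad d\ge3,\quad p>\frac{d+2}{d-2},
\end{equation}
that start near the ground state $Q$, the radial solution of $\Delta Q+Q^p=0$ with $Q(0)=1$. This function is positive and behaves like $c_\infty|x|^{-m}$ at infinity, where $m=\frac2{p-1}$ and $c_\infty^{p-1}=m(d-2-m)$. It generates the steady states $Q_\lambda(x)=\lambda^mQ(\lambda x)$. The Joseph--Lundgren exponent is $p_{JL}=1+\frac4{d-4-2\sqrt{d-1}}$ if $d\ge11$, and $p_{JL}=\infty$ otherwise. The numbers
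\[
\nu=\Big(\frac{(d-2)^2}4-pc_\infty^{p-1}\Big)^{\frac12},\qquad \gamma=\frac{d-2}2-\nu
\]
are real precisely when $p\ge p_{JL}$. We measure perturbations in the norms
\[
\|v\|_{(\ell)}=\sum_{|\alpha|\le12d}\big\|\jx^{\ell+|\alpha|}\p^\alpha v\big\|_{L^\infty}.
\]

\begin{thm}\label{thm:main}
The following statements hold for \eqref{eq:NLS}.
\begin{enumerate}
\item[(i)] Let $p\ge p_{JL}$ and $\ell>\gamma$. If $\|u(0)-Q\|_{(\ell)}$ is small, then there is a unique global solution, and $\|u(t)/Q-1\|_{L^\infty}\to0$ at a polynomial rate. For $\ell>d/2$, the difference $u-Q$ scatters to a free wave in $\dot H^1$.
\item[(ii)] Let $p>p_{JL}$ and $\ell<\gamma$. There are global solutions with $\|u(0)-Q\|_{(\ell)}$ arbitrarily small and with any one of the following behaviors as $t\to\infty$: $\|u(t)\|_{L^\infty}\to\infty$, or $\|u(t)\|_{L^\infty}\to0$, or $u(t)$ accumulates in $L^\infty$ at every $Q_\lambda$.
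\item[(iii)] If $p<p_{JL}$, then $Q$ is nonlinearly unstable under Schwartz perturbations.
\end{enumerate}
\end{thm}

Theorems~\ref{thm:stable}, \ref{thm:drift} and~\ref{thm:unstable} give the precise statements. The power $p$ is real and no symmetry is imposed. By a solution we mean a classical one such that, on each compact time interval,
\begin{equation}\label{eq:class}
|u|\simeq Q,\qquad \p_x^\alpha u\text{ is continuous and }|\p_x^\alpha u|\les Q\quad\text{for }|\alpha|\le d.
\end{equation}
Like $Q$, these solutions lie outside the energy space. The rate in (i) is $t^{-\kappa}$ for any $\kappa<\min(1,\frac{\ell-\gamma}2)$. The bound $\frac{\ell-\gamma}2$ cannot be exceeded when $p>p_{JL}$, see Corollary~\ref{cor:sharp}. We do not claim that the bound $1$ or the number of derivatives is optimal. The threshold $\gamma$ is forced even at $p=p_{JL}$, since $\|Q_\lambda-Q\|_{(\ell)}\to0$ as $\lambda\to1$ whenever $\ell<\gamma$. For $p>p_{JL}$ this also happens at $\ell=\gamma$.

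\smallskip

Merle, Rapha\"el and Rodnianski~\cite{MRR} constructed solutions of \eqref{eq:NLS} which concentrate $Q$ in finite time, for a class of odd integers $p>p_{JL}$. Their data cancel the tail of $Q$. In the second comment on their main theorem they state the expectation that $Q$ is asymptotically stable under well localized perturbations. Part~(i) confirms this, and it includes the endpoint $p=p_{JL}$ and non-smooth powers. Li~\cite{Li1,Li2} recently obtained a continuum of blow-up rates as well as multi-bubble blow-up. To our knowledge the stability question had remained open. In the energy critical case in $\R^3$, solutions which blow up or vanish in infinite time are due to Ortoleva--Perelman~\cite{OP}.

For the heat equation $\p_tu=\Delta u+u^p$ the corresponding picture is classical. Gui--Ni--Wang~\cite{GNW} found the change of stability at $p_{JL}$, and Fila--Winkler--Yanagida~\cite{FWY} related the convergence rate to the decay of the data. Pol\'a\v cik--Yanagida~\cite{PY1,PY2} constructed unbounded and nonconvergent global solutions. These works rest on the comparison principle. For the wave equation, Karageorgis--Strauss~\cite{KS} proved instability below $p_{JL}$.

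\smallskip

The linearization of \eqref{eq:NLS} couples the operators $-\Delta-pQ^{p-1}$ and $-\Delta-Q^{p-1}$. Their potentials have inverse square tails with different coefficients, and the first one reaches the Hardy constant at $p=p_{JL}$. The coupling is therefore not a short-range perturbation of the scalar theory of Burq--Planchon--Stalker--Tahvildar-Zadeh~\cite{BPST}, and the generator is not skew-adjoint on $L^2$. A sign makes up for the lack of decay: since $|x|^2Q^{p-1}$ is increasing, the commutator with dilations dominates the energy. This lets us use Mourre's differential inequality~\cite{Mou}, in the form known as the weakly conjugate operator method~\cite{BKM,Ric}.

There are two further difficulties. The nonlinearity can be very rough at $u=0$, so we keep the solution away from zero, as in Cazenave--Naumkin~\cite{CN}. The spatial decay needed for this comes from Klainerman's rotation fields~\cite{Kla}, combined with local decay in the manner of Keel--Smith--Sogge~\cite{KSS}. Moreover, for $\ell$ near $\gamma$ the local decay is too slow to be square integrable in time. We work instead with the $L^1$ norm of the Fourier transform in time. At frequency $\tau$ the spatial weight changes at $|x|\simeq|\tau|^{-1/2}$, as is familiar from low energy resolvent analysis, cf.~\cite{Vas}. This weight is submultiplicative in $\tau$, which gives a product estimate.

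\smallskip

Section~\ref{sec:spec} contains the resolvent bounds. Section~\ref{sec:linear} turns them into estimates for the forced linear flow, and Section~\ref{sec:nonlinear} shows how to correct an approximate solution without altering its past. The three parts of Theorem~\ref{thm:main} are proved in Sections~\ref{sec:stable}--\ref{sec:unstable}.

\section{Spectral analysis of the linearized operator}\label{sec:spec}

We write $r=|x|$ and $D_j=\{2^j\le\jx<2^{j+1}\}$ for $j\ge0$. The class $S^a$ consists of the smooth functions with $|\p^\alpha b(x)|\les_\alpha\jx^{a-|\alpha|}$, and $\cS$ is the Schwartz space. We fix a smooth even cutoff $0\le\chi\le1$ which equals $1$ on $[-1,1]$ and is supported in $[-2,2]$. Constants may depend on $d$, $p$ and the fixed exponents. Unless we say otherwise, $p\ge p_{JL}$.

\subsection{The ground state and the energy form}

Identify $\CC$ with $\R^2$, so that multiplication by $i$ becomes $J=\left(\begin{smallmatrix}0&-1\\1&0\end{smallmatrix}\right)$. Set $\Phi(u)=|u|^{p-1}u$ and $\cD(u)=\p_tu-i\Delta u-i\Phi(u)$. Then
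\begin{equation}\label{eq:lin}
\cD(Q+v)=Pv-\cN(v),\qquad P=\p_t+J\cL,\qquad \cL=-\Delta-W,\qquad W=Q^{p-1}\begin{pmatrix}p&0\\0&1\end{pmatrix}.
\end{equation}
Here $\cN(v)=Q^p\,n(v/Q)$, where $n:\R^2\to\R^2$ is real-analytic near the origin and vanishes there to second order. In the linear analysis we allow $\CC^2$-valued functions, and $i$ then denotes the scalar imaginary unit.

We use two classical facts, see \cite{JL,Wang,GNW}. For every $p>\frac{d+2}{d-2}$ one has $Q>0$ and $r^mQ\to c_\infty$ as $r\to\infty$. If $p\ge p_{JL}$, then $Q_\lambda$ is increasing in $\lambda$; equivalently, $r^mQ$ is increasing in $r$.

\begin{lem}\label{lem:Q}
For all $p>\frac{d+2}{d-2}$ one has $Q\in S^{-m}$ and $Q\simeq\jx^{-m}$. If $p\ge p_{JL}$, then $\gamma>m+2$, and $\Lambda Q:=(m+x\cdot\nabla)Q$ belongs to $S^{-a}$ for every $a<\gamma$. If $\nu>0$, then $\Lambda Q\in S^{-\gamma}$. Finally, for $p\ge p_{JL}$,
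\begin{equation}\label{eq:U}
U:=(2+x\cdot\nabla)W\ge0,\qquad U\in S^{-4}.
\end{equation}
\end{lem}
\begin{proof}
The function $y(s)=e^{ms}Q(e^s)$ solves
\[
y''+(d-2-2m)y'+y^p-c_\infty^{p-1}y=0 .
\]
Since $d-2-2m>0$ and $y\to c_\infty$, we have $y'\to0$ as $s\to\infty$. The equation then bounds all derivatives, which gives the first claim.

Let $p\ge p_{JL}$. From $pm=m+2$ we get $\gamma(d-2-\gamma)=(m+2)(d-2-m)$. The function $a(d-2-a)$ increases on $[0,\frac{d-2}2]$, so $\gamma>m$. The same identity then gives $\gamma>m+2$.

The linearization of the ODE at $c_\infty$ has the exponents $m-\gamma$ and $m-\gamma-2\nu$. Hence $(y-c_\infty,y')=O(e^{(m-a)s})$ for every $a<\gamma$. If $\nu>0$ the exponents are distinct, and variation of constants applied to the quadratic remainder allows $a=\gamma$. Higher derivatives obey the same bounds by the equation. It remains to note that $\Lambda Q=r^{-m}y'(\log r)\ge0$ and $(2+x\cdot\nabla)Q^{p-1}=(p-1)Q^{p-2}\Lambda Q$.
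\end{proof}

The endpoint $\nu=0$ costs a small power of $\jx$. To treat all cases together, we put
\[
\delta_0=0\quad\text{if }\nu>0,\qquad\text{and fix any }\delta_0\in(0,\tfrac14]\quad\text{if }\nu=0.
\]

\begin{lem}\label{lem:energy}
For $u\in H^1(\R^d;\CC^2)$, the form $\cE(u)=\langle\cL u,u\rangle$ satisfies $\cE(u)\ge\nu^2\|r^{-1}u\|_{L^2}^2$ and
\begin{equation}\label{eq:coer}
\|\jx^{-\delta_0}\nabla u\|_{L^2}^2+\|\jx^{-1-\delta_0}u\|_{L^2}^2\les\cE(u).
\end{equation}
\end{lem}
\begin{proof}
By density we may take $u\in C_c^\infty(\R^d\setminus\{0\})$. Put $s=\log r$, $\vartheta=x/r$ and $g=r^{\frac{d-2}2}u$. Then
\[
\cE(u)\ge\iint\big(|\p_sg|^2+|\nabla_\vartheta g|^2+\Theta|g|^2\big)\,ds\,d\vartheta,\qquad \Theta=\frac{(d-2)^2}4-pr^2Q^{p-1}\ge\nu^2.
\]
This proves the first bound. For \eqref{eq:coer} it remains to control $\iint\langle e^s\rangle^{-2\delta_0}|g|^2$, which is immediate if $\nu>0$. In any case $\Theta\ge1$ on some half-line $s\le s_0$. For $s\ge s_0$, Cauchy--Schwarz therefore gives
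\[
|g(s,\vartheta)|^2\les\langle s\rangle\int\big(|\p_sg|^2+\Theta|g|^2\big)(s',\vartheta)\,ds'.
\]
This suffices when $\delta_0>0$.
\end{proof}

\subsection{Resolvent bounds}

The matrix $\sigma=iJ$ is Hermitian with eigenvalues $\pm1$, and
\begin{equation}\label{eq:pencil}
i\omega+J\cL=J(\cL-\omega\sigma),\qquad\omega\in\CC.
\end{equation}
We first record a qualitative statement.

\begin{lem}\label{lem:Fred}
Let $a,b\in\CC\setminus\{0\}$ with $b/a\notin\R$, and let $M\in S^{-2}$ be matrix-valued. Then $H=-a\Delta-b\sigma+M:H^2\to L^2$ is Fredholm of index zero. If $u\in L^2$ and $Hu\in\cS$, then $u\in\cS$.
\end{lem}
\begin{proof}
The multiplier $(a|\xi|^2-b\sigma)^{-1}$ is a smooth symbol of order $-2$. It thus maps $\jx^{-k}H^l$ to $\jx^{-k}H^{l+2}$ for all $k,l\ge0$. Multiplication by $M$ is compact from $H^2$ to $L^2$ and gains two powers of $\jx$. Both claims follow, the second by iteration.
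\end{proof}

The sign in \eqref{eq:U} enters through the next proposition.

\begin{prop}\label{prop:Mourre}
For $\Im\omega<0$ the operator $\cL-\omega\sigma:H^2\to L^2$ is invertible, and uniformly in $\omega$
\[
\|\jx^{-1-\delta_0}(\cL-\omega\sigma)^{-1}f\|_{L^2}\les\|\jx^{1+\delta_0}f\|_{L^2}.
\]
\end{prop}
\begin{proof}
The operator $A=x\cdot\nabla+\frac d2$ is skew-symmetric and commutes with $\sigma$. We compute
\[
\cB:=[\cL,A]=2\cL+U,\qquad[\cB,A]=4\cL+2U-(x\cdot\nabla U).
\]
Let $\zeta=\bar\omega/|\omega|$, so that $\Im\zeta>0$, and set
\[
H_\theta=\zeta\cL+i\theta\cB-|\omega|\sigma,\qquad0\le\theta\le1.
\]
Then $H_0=\zeta(\cL-\omega\sigma)$, and $\Im\langle H_\theta u,u\rangle\ge(\Im\zeta+2\theta)\cE(u)$ by \eqref{eq:U}. By Lemmas~\ref{lem:energy} and~\ref{lem:Fred}, both $H_\theta$ and $H_\theta^*$ are invertible, and their inverses preserve $\cS$.

Take $f\in\cS$ with $\|\jx^{1+\delta_0}f\|_{L^2}=1$. Put $u=H_\theta^{-1}f$, $u^*=(H_\theta^*)^{-1}f$, and $I(\theta)=\langle u,f\rangle=\langle f,u^*\rangle$. The function $I$ is smooth on $[0,1]$. Taking imaginary parts,
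\begin{equation}\label{eq:quad}
\theta\cE(u)+\theta\cE(u^*)\le|I(\theta)|.
\end{equation}
As $|I|\les\cE(u)^{1/2}$ by \eqref{eq:coer}, we obtain $|I(1)|\les1$. Next, $I'=-i\langle\cB u,u^*\rangle$ and $\zeta\cB=[H_\theta,A]-i\theta[\cB,A]$. Consequently
\begin{align*}
|I'|&\le|\langle Au,f\rangle|+|\langle f,Au^*\rangle|+\theta|\langle[\cB,A]u,u^*\rangle|\\
&\les\cE(u)^{\frac12}+\cE(u^*)^{\frac12}+\theta\,\cE(u)^{\frac12}\cE(u^*)^{\frac12}\les\theta^{-\frac12}(1+|I|),
\end{align*}
where we used \eqref{eq:coer}, $U\in S^{-4}$, and \eqref{eq:quad}. Gr\"onwall's inequality gives $|I(0)|\les1$. Polarization and density complete the proof.
\end{proof}

Slowly decaying data call for a refinement at low frequencies. Fix $\rho\in\{0,\nu\}$. Let $\delta=\delta_0$ if $\rho=0$, and $\delta=\frac14$ if $\rho>0$. For $\tau\in\R$ define $h_\tau(x)=\big(1+\min(|\tau|,1)\jx^2\big)^{1/2}$ and
\[
\|f\|_{X_\tau}=\|\jx^{-1-\rho-\delta}h_\tau^\rho f\|_{L^2},\qquad
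\|f\|_{Y_\tau}=\sum_{j\ge0}\|\jx^{1-\rho+\delta_0}h_\tau^\rho f\|_{L^2(D_j)}.
\]

\begin{prop}\label{prop:res}
Uniformly in $\Im\omega<0$ and compactly supported $f\in L^2$,
\[
\|(\cL-\omega\sigma)^{-1}f\|_{X_{|\omega|}}\les\|f\|_{Y_{|\omega|}}.
\]
\end{prop}
\begin{proof}
The case $\rho=0$ follows from Proposition~\ref{prop:Mourre}. Let $\rho=\nu>0$, $u=(\cL-\omega\sigma)^{-1}f$, and $k=\min(|\omega|,1)^{1/2}$. Normalize $\|f\|_{Y_{|\omega|}}=1$. Since $h_{|\omega|}\simeq1+k\jx$, Proposition~\ref{prop:Mourre} yields
\begin{equation}\label{eq:outer}
k^\nu\|\jx^{-1}u\|_{L^2}\les k^\nu\|\jx f\|_{L^2}\les1.
\end{equation}
This gives the claim in the region $\jx\ge R:=c/k$, where $c\in(0,1)$ is a constant to be chosen. We may thus assume $R>1$, in which case $|\omega|=c^2R^{-2}$. Because $\delta>0$, it is enough to bound
\[
K=\sup_j\|\jx^{-1-\nu}\chi(\jx/R)u\|_{L^2(D_j)}.
\]
We use an Agmon-type weight which is flat on one shell. Given $j$, let $\phi$ equal $\jx^{-\nu}$ for $\jx\le2^j$, $2^{-j\nu}$ on $D_j$, and $(\jx/2)^{-\nu}$ for $\jx\ge2^{j+1}$. Then $\phi\simeq\jx^{-\nu}$ uniformly in $j$, and $\psi=\phi\,\chi(\jx/R)$ satisfies
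\[
|\nabla\psi|^2\le\nu^2\jx^{-2}\psi^2\one_{\R^d\setminus D_j}+CR^{-2\nu}\jx^{-2}.
\]
By Lemma~\ref{lem:energy} and an integration by parts,
\[
\nu^2\int\jx^{-2}\psi^2|u|^2\le\cE(\psi u)=\Re\langle f+\omega\sigma u,\psi^2u\rangle+\int|\nabla\psi|^2|u|^2.
\]
Subtract the integral over $\R^d\setminus D_j$ from both sides. Estimating the remaining terms shell by shell, and using \eqref{eq:outer}, we find
\[
\int_{D_j}\jx^{-2}\psi^2|u|^2\les K\sum_l\|\jx^{1-\nu}f\|_{L^2(D_l)}+|\omega|R^2K^2+R^{-2\nu}k^{-2\nu}\le K+c^2K^2+c^{-2\nu}.
\]
The implicit constant does not depend on $c$. Taking the supremum over $j$ and then $c$ small gives $K\les1$.
\end{proof}

\section{The forced linear flow and vector fields}\label{sec:linear}

Write $v(t,x)=\int e^{it\tau}\hat v(\tau,x)\,d\tau$. Fix $\kappa\in[0,1)$, let $q=(1-\kappa)^{-1}$, and set
\[
\|v\|_{X^0}=\big\|\,\|\hat v(\tau)\|_{X_\tau}\big\|_{L^1_\tau\cap L^q_\tau},\qquad\|v\|_X=\sum_{|\alpha|\le2d}\|Z^\alpha v\|_{X^0}.
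\]
Here $Z^\alpha$ runs over the words of length $|\alpha|$ in the vector fields
\[
\p_j,\qquad\Omega_{jk}=x_j\p_k-x_k\p_j\quad(1\le j,k\le d),\qquad Z_0=2t\p_t+x\cdot\nabla.
\]
The Banach spaces $Y^0$ and $Y$ are built from $Y_\tau$ in the same way. A subscript $+$ denotes the closed subspace of functions supported in $t\ge0$. Multiplication by a function in $S^0$ is bounded on all of these spaces. Since $\delta+\delta_0<1$,
\begin{equation}\label{eq:XY}
\text{multiplication by any }b\in S^{-3}\text{ is bounded from }X^0\text{ to }Y^0\text{ and from }X\text{ to }Y.
\end{equation}

\begin{prop}\label{prop:G}
There is a bounded operator $G:Y_+\to X_+$ with $PGF=F$. It preserves $\R^2$-valued functions. If $F=0$ for $t\le T$, then $GF=0$ for $t\le T$.
\end{prop}
\begin{proof}
All derivatives of $W$ are bounded, so the group $e^{-tJ\cL}$ and its transpose act on each $H^k$ and on $\cS$. By duality, a tempered distribution $v$ supported in $t\ge0$ with $Pv=0$ for $t<T$ vanishes for $t<T$. Hence $GF$ is unique, and the last two claims follow once it is constructed.

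The group conserves $\cE$. Its orbits $v(t)$ therefore obey $\frac d{dt}\|v\|_{L^2}\les\|\jx^{-2}v\|_{L^2}\les\cE(v(0))^{1/2}$, and so $\|e^{-tJ\cL}\|_{H^1\to L^2}\les\langle t\rangle$.

We first construct $G:Y^0_+\to X^0_+$. After truncating and mollifying in $x$, we may assume by density that $F$ has compact support in $x$ and $\hat F\in L^1_\tau H^1_x$. For $\eta>0$ let
\[
v_\eta(t)=\int_0^\infty e^{-\eta s}e^{-sJ\cL}F(t-s)\,ds.
\]
By Fubini's theorem and \eqref{eq:pencil}, $\hat v_\eta(\tau)=-(\cL-\omega\sigma)^{-1}J\hat F(\tau)$ with $\omega=\tau-i\eta$. We have $h_\tau\le h_{|\omega|}$ everywhere, and $h_{|\omega|}\le2h_\tau$ on the spatial support of $F$ if $\eta$ is small. Proposition~\ref{prop:res} thus gives
\begin{equation}\label{eq:ptw}
\|\hat v_\eta(\tau)\|_{X_\tau}\le Ca(\tau),\qquad a(\tau):=\|\hat F(\tau)\|_{Y_\tau}.
\end{equation}
As $\eta\to0$, $v_\eta$ converges in $L^2_x$, locally uniformly in time, to the Duhamel solution $v$ of $Pv=F$. The functions obeying \eqref{eq:ptw} form a closed, bounded, convex subset of the Hilbert space with squared norm $\int_{\{a>0\}}\|\cdot\|_{X_\tau}^2a^{-1}\,d\tau$. By weak compactness $\hat v$ obeys \eqref{eq:ptw} as well. Hence $\|v\|_{X^0}\les\|F\|_{Y^0}$.

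Now let $F\in Y_+$ and $v=GF$. The commutation rules
\[
P\Omega_{jk}=\Omega_{jk}P,\qquad P\p_j=\p_jP+J(\p_jW),\qquad PZ_0=(Z_0+2)P+JU
\]
and Lemma~\ref{lem:Q} show that, in the sense of distributions,
\[
PZ^\alpha v=\sum_{|\beta|\le|\alpha|}c_\beta Z^\beta F+\sum_{|\beta|<|\alpha|}b_\beta Z^\beta v
\]
with constants $c_\beta$ and matrices $b_\beta\in S^{-3}$. By induction on $|\alpha|$ and \eqref{eq:XY}, the right side lies in $Y^0_+$ with norm $\les\|F\|_Y$. By uniqueness, $Z^\alpha v$ is its image under $G$.
\end{proof}

The rotations give decay in space, and $Z_0$ gives decay in time. Let $\Gamma^\alpha$ denote words in $\p_j$ and $\Omega_{jk}$ only. Sobolev's inequality on unit balls and on $(r-1,r+1)\times\mathbb S^{d-1}$ gives the standard bound
\begin{equation}\label{eq:Sob}
|f(x)|\les\jx^{-\frac{d-1}2}\sum_{|\alpha|\le d}\|\Gamma^\alpha f\|_{L^2(\{y:\,||y|-|x||\le1\})}.
\end{equation}

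\begin{lem}\label{lem:decay}
Let $v\in X$. There is a function $a_v\ge0$ with $\|a_v\|_{L^1\cap L^q}\les\|v\|_X$ such that
\begin{equation}\label{eq:hatptw}
h_\tau(x)^\rho\,|\widehat{Z^\alpha v}(\tau,x)|\le a_v(\tau)\jx^{-m-1},\qquad|\alpha|\le d.
\end{equation}
For these $\alpha$, the function $Z^\alpha v$ is continuous and $|Z^\alpha v|\les Q\|v\|_X$. Moreover $\|v(t)/Q\|_{L^\infty}\to0$ as $t\to\infty$, and
\begin{equation}\label{eq:decay}
|v(t,x)|\les\langle t\rangle^{-\kappa}Q(x)\|v\|_X.
\end{equation}
\end{lem}
\begin{proof}
The weight in $X_\tau$ varies by a bounded factor on shells of unit width, uniformly in $\tau$. Also $\frac{d-1}2-1-\rho-\delta\ge\gamma-\frac34>m+1$. So \eqref{eq:Sob} implies \eqref{eq:hatptw}. Integration in $\tau$ and the Riemann--Lebesgue lemma give all the other claims, except for \eqref{eq:decay} with $\kappa>0$ and $|t|\ge1$.

In that case fix $x$ and let $g=\hat v(\cdot,x)$. The Fourier transform of $2t\p_tv=Z_0v-x\cdot\nabla v$ is $-2(\tau g)'$. By \eqref{eq:hatptw},
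\[
\|g\|_{L^q}+\|\tau g'\|_{L^q}\les\jx^{-m}\|v\|_X.
\]
Split the inversion integral by means of $\chi(t\tau)$, and integrate by parts away from $\tau=0$. H\"older's inequality then gives
\[
|v(t,x)|\les\int_{|t\tau|\le2}|g|\,d\tau+|t|^{-1}\int_{|t\tau|\ge1}|g'|\,d\tau\les|t|^{-\kappa}\big(\|g\|_{L^q}+\|\tau g'\|_{L^q}\big).\qedhere
\]
\end{proof}

Our approximate solutions will be estimated by the following criterion.

\begin{lem}\label{lem:symbol}
Let $b\in C^{3d}(\R^{1+d})$, $t_j\ge1$ and $B_j\ge0$. Suppose that on $\R\times D_j$ the function $b$ vanishes for $|t|\ge8t_j$ and satisfies
\[
|(t_j\p_t)^k(2^j\p_x)^\alpha b|\le B_j,\qquad k+|\alpha|\le3d.
\]
Put $\gamma_\rho=\frac{d-2}2-\rho$ and $M_j=B_j\,t_j^\kappa(1+4^j/t_j)^{\rho/2}$. Then
\[
\|b\|_X\les\sum_j2^{j(\gamma_\rho-\delta)}M_j,\qquad\|b\|_Y\les\sum_j2^{j(\gamma_\rho+2+\delta_0)}M_j.
\]
\end{lem}
\begin{proof}
On $D_j$, integrating by parts $d$ times in $t$ gives $|\widehat{Z^\alpha b}|\les B_jt_j\langle t_j\tau\rangle^{-d}$ for $|\alpha|\le2d$. There we also have $h_\tau^2\les(1+4^j/t_j)\langle t_j\tau\rangle$. The claim follows since $|D_j|\simeq2^{jd}$ and $\|t_j\langle t_j\tau\rangle^{\rho/2-d}\|_{L^1\cap L^q}\les t_j^\kappa$.
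\end{proof}

\section{Control of the nonlinearity}\label{sec:nonlinear}

From here on, functions of $(t,x)$ take values in $\R^2=\CC$, or in $\R$ when we work with components.

\begin{lem}\label{lem:N}
If $\|v\|_X$ and $\|w\|_X$ are sufficiently small, then
\[
\|\cN(v)-\cN(w)\|_Y\les(\|v\|_X+\|w\|_X)\|v-w\|_X.
\]
\end{lem}
\begin{proof}
We claim that for scalar $v,w$ and any $b\in S^{m+1}$,
\begin{equation}\label{eq:product}
\|bvw\|_X\les_b\|v\|_X\|w\|_X.
\end{equation}
By the Leibniz rule, $Z^\alpha(bvw)$ is a sum of terms $b'Z^\beta v\,Z^{\beta'}w$ with $b'\in S^{m+1}$ and $|\beta|+|\beta'|\le2d$. By symmetry we may assume $|\beta|\le d$. Since $h_\tau\le h_{\tau'}h_{\tau-\tau'}$, the bound \eqref{eq:hatptw} shows that the Fourier transform of this term has $X_\tau$ norm
\[
\les\int a_v(\tau')\,\|\widehat{Z^{\beta'}w}(\tau-\tau')\|_{X_{\tau-\tau'}}\,d\tau'.
\]
Young's inequality proves \eqref{eq:product}.

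Both $Q^{-1}$ and $\jx^3Q^{p-2}$ belong to $S^{m+1}$. By \eqref{eq:XY} and repeated use of \eqref{eq:product},
\[
\|Q^{p-k}v_1\cdots v_k\|_Y\le C^k\|v_1\|_X\cdots\|v_k\|_X,\qquad k\ge2.
\]
The lemma follows by summing the Taylor series of $n$ in $\cN(v)=Q^pn(v/Q)$.
\end{proof}

We abbreviate $\cD(u;z)=\cD(u+z)-\cD(u)$. The next proposition removes the error of an approximate solution $Q+w$.

\begin{prop}\label{prop:fix}
There exists $c_0>0$ with the following property. If $w\in X$ and $F\in Y_+$ have norms at most $c_0$, then there is $z=z[w,F]\in X_+$ with
\[
\cD(Q+w;z)=F,\qquad\|z\|_X\les\|F\|_Y.
\]
It depends continuously on $(w,F)$. For each $T$, the restriction of $z$ to $t\le T$ is determined by the restrictions of $w$ and $F$ to $t\le T$.
\end{prop}
\begin{proof}
By \eqref{eq:lin} it suffices to solve $z=G\big(\cN(w+z)-\cN(w)+F\big)$. Proposition~\ref{prop:G} and Lemma~\ref{lem:N} show that the right side is a uniform contraction on the ball of radius $2\|G\|c_0$ in $X_+$, if $c_0$ is small. The last assertion holds for each Picard iterate starting from $0$, and thus for the limit.
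\end{proof}

The following uniqueness statement is valid for all $p>\frac{d+2}{d-2}$.

\begin{lem}\label{lem:unique}
Two solutions $u,\tilde u$ on $[0,T]$ in the class \eqref{eq:class} with the same data coincide.
\end{lem}
\begin{proof}
Let $w=u-\tilde u$. The homogeneity of $\Phi$ and \eqref{eq:class} give
\[
|\nabla^j(\Phi(u)-\Phi(\tilde u))|\les\sum_{k\le j}|\nabla^kw|,\qquad j\le d.
\]
For $0<\eta\le1$ let $e_j(t)=\|\langle\eta x\rangle^{-d}\jx^{-j}\nabla^jw(t)\|_{L^2}^2$. The logarithmic gradients of these weights are $O(\jx^{-1})$, uniformly in $\eta$. The local mass identity for $\nabla^jw$ therefore yields $e_j'\les e_0+\dots+e_{j+1}$ for $j<d$, while $e_d\les1$ by \eqref{eq:class}. Applying Gr\"onwall's inequality and letting $\eta\to0$, we get $w\in L^\infty_tL^2_x$. Duhamel's formula for $e^{it\Delta}$ now gives $\|w(t)\|_{L^2}\les\int_0^t\|w(s)\|_{L^2}\,ds$, so $w=0$.
\end{proof}

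\section{Asymptotic stability and scattering}\label{sec:stable}

To apply Proposition~\ref{prop:fix} we convert the data into a forcing term. Suppose that $\|v_0\|_{(\ell)}\le\eps\ll1$ with $\ell\ge m$. Let
\begin{equation}\label{eq:V}
V(t,x)=\sum_{k=0}^{4d}t^kv_k(x)
\end{equation}
be the polynomial for which $PV-\cN(V)=O(t^{4d})$ at $t=0$. Thus $(k+1)v_{k+1}$ equals $-J\cL v_k$ plus the coefficient of $t^k$ in $\cN(V)$. For $k\ge1$ this coefficient is a linear combination of the terms
\[
Q^p\,n^{(l)}(v_0/Q)\big[v_{k_1}/Q,\dots,v_{k_l}/Q\big],\qquad k_1+\dots+k_l=k,\quad k_1,\dots,k_l\ge1.
\]
Since $Q^{p-1}\in S^{-2}$ and $\ell\ge m$, induction on $k$ gives
\begin{equation}\label{eq:vk}
|\p^\alpha v_k|\les\eps\jx^{-\ell-2k-|\alpha|},\qquad|\alpha|\le12d-2k.
\end{equation}
We are ready for the precise form of Theorem~\ref{thm:main}(i).

\begin{thm}\label{thm:stable}
Let $d\ge11$, $p\ge p_{JL}$, $\ell>\gamma$, and $0<\kappa<\min(1,\frac{\ell-\gamma}2)$. There is $\eps_0>0$ such that, whenever $\eps:=\|v_0\|_{(\ell)}\le\eps_0$, equation \eqref{eq:NLS} has a unique global solution with $u(0)=Q+v_0$. It satisfies
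\begin{equation}\label{eq:rate}
|u(t,x)-Q(x)|\les\eps\langle t\rangle^{-\kappa}Q(x),\qquad(t,x)\in\R^{1+d}.
\end{equation}
If $\ell>d/2$, then there are $v_\pm\in\dot H^1$ with
\[
\|u(t)-Q-e^{it\Delta}v_\pm\|_{\dot H^1}\to0\qquad\text{as }t\to\pm\infty.
\]
For $p>p_{JL}$ this holds with $H^1$ in place of $\dot H^1$.
\end{thm}
\begin{proof}
Uniqueness is Lemma~\ref{lem:unique}, and by time reversal it suffices to consider $t\ge0$. With $V$ from \eqref{eq:V}, put
\[
w=\chi(t/\jx^2)V,\qquad E=\one_{t\ge0}\big(\cN(w)-Pw\big).
\]
The sharp cutoff is harmless because $\cN(w)-Pw$ vanishes to order $4d$ at $t=0$. By \eqref{eq:vk}, Lemma~\ref{lem:symbol} applies with $t_j=4^j$. We have $B_j\les\eps2^{-j\ell}$ for $w$, and $B_j\les\eps2^{-j(\ell+2)}$ for $E$. Hence
\begin{equation}\label{eq:data}
\|w\|_X+\|E\|_Y\les\eps\qquad\text{provided that}\quad\ell>\gamma_\rho+2\kappa+\delta_0.
\end{equation}
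This condition holds for $\rho=\nu$, where $\gamma_\rho=\gamma$, if $\delta_0$ is taken small in the case $\nu=0$.

Let $v=w+z[w,E]$ and $u=Q+v$. For $t\ge0$ we have $\cD(u)=\cD(Q+w)+E=0$. Moreover $v(0)=v_0$ and $\|v\|_X\les\eps$. Lemma~\ref{lem:decay} gives \eqref{eq:class} and \eqref{eq:rate}, and the equation shows that $\p_tu$ is continuous.

Now let $\ell>d/2$. Then \eqref{eq:data} also holds with $\rho=0$, $\kappa=\frac12$ and $\delta_0<\ell-\frac d2$. After decreasing $\eps_0$, this choice produces the same solution by uniqueness. Here $q=2$, so Plancherel's theorem gives $\jx^{-1-\delta_0}(|v|+|\nabla v|)\in L^2_{t,x}$. The function $f=\Phi(u)-\Phi(Q)$ obeys $|f|+|\nabla f|\les\jx^{-2}(|v|+|\nabla v|)$. Therefore
\[
\jx^{1-\delta_0}(|f|+|\nabla f|)\in L^2(\R_+\times\R^d),\qquad e^{-it\Delta}v(t)=v_0+i\int_0^te^{-is\Delta}f(s)\,ds.
\]
The Kato--Yajima estimate~\cite{KY} states that
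\[
\big\||x|^{a-1}|\nabla|^ae^{it\Delta}g\big\|_{L^2_{t,x}}\les\|g\|_{L^2},\qquad0\le a<\tfrac12,\quad d\ge3.
\]
Its dual form with $a=\delta_0$ shows that $e^{-it\Delta}v(t)$ is Cauchy in $\dot H^{\delta_0}\cap\dot H^{1+\delta_0}$ as $t\to\infty$. This space embeds in $\dot H^1$, and it equals $H^1$ when $\nu>0$.
\end{proof}

\section{Slowly decaying data and drift of the scale}\label{sec:drift}

In this section $p>p_{JL}$, and the spaces $X,Y$ are taken with $\rho=\nu$ and $q=1$. Following the idea of Pol\'a\v cik--Yanagida~\cite{PY1,PY2}, we place the tails of different ground states on widely separated shells. We begin with a single transition from $Q_\lambda$ to $Q$. The point is that its cost does not depend on where the shell lies.

Let $R\ge2$ and let $\eps=|\lambda-1|$ be small. Let $V$ be the polynomial \eqref{eq:V} associated with
\begin{equation}\label{eq:step}
v_0=(Q_\lambda-Q)\chi(r/R),
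\end{equation}
and define
\[
w=\chi(t/R^2)V,\qquad E=\one_{t\ge0}\big(\cN(w)-Pw\big),\qquad g=\chi(t/\jx^2)(Q+V-Q_\lambda).
\]

\begin{lem}\label{lem:step}
The functions $w$ and $E$ have compact support, $g$ vanishes for $r\le R$, and $Q+w=Q_\lambda+g$ for $|t|\le R^2$. Uniformly in $R$ and in $1\le T\le R^2/2$,
\[
\|w\|_X+\|E\|_Y\les\eps,\qquad\|g\|_X\les\eps R^{-\frac14},\qquad\|\chi(t/T)E\|_Y\les\eps TR^{-2}.
\]
\end{lem}
\begin{proof}
Since $\Lambda Q\in S^{-\gamma}$, we have $\|v_0\|_{(\gamma)}+\|Q_\lambda-Q\|_{(\gamma)}\les\eps$. So \eqref{eq:vk} holds with $\ell=\gamma$. The function $Q+v_0$ solves the stationary equation off the shell $R\le r\le2R$. Hence $v_k$ is supported in this shell for $k\ge1$, and the first sentence follows.

We now apply Lemma~\ref{lem:symbol}. For $w$ take $t_j=R^2$ and $B_j\les\eps2^{-j\gamma}$; only $2^j\les R$ contribute. For $g$ take $t_j=4^j$ and the same $B_j$; only $2^j\gtrsim R$ contribute. Since $\delta=\frac14$, this gives both $X$ bounds.

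On $r\le R$ we have $J\cL v_0=\cN(v_0)$. With $\chi$ evaluated at $t/R^2$, it follows that
\[
\cN(w)-Pw=\cN(\chi v_0)-\chi\cN(v_0)-R^{-2}\chi'v_0
\]
there. Together with \eqref{eq:vk} on the shell, this allows $t_j=R^2$ and
\[
B_j\les\eps R^{-2}2^{-j\gamma}+\eps^22^{j(m-2-2\gamma)}
\]
for $E$. Thus $\|E\|_Y\les\sum_{2^j\les R}\big(\eps4^jR^{-2}+\eps^22^{j(m-\gamma)}\big)\les\eps$.

Finally, $\chi(t/T)E$ is supported in the shell and vanishes to order $4d$ at $t=0$. By Taylor's formula we may take $t_j=T$ and $B_j\les\eps R^{-\gamma-2}(T/R^2)^{4d}$. Its $Y$ norm is therefore $\les\eps(T/R^2)^{4d-\nu/2}$.
\end{proof}

\begin{cor}\label{cor:sharp}
If $p>p_{JL}$ and $\ell>\gamma$, then \eqref{eq:rate} cannot hold for all small data with an exponent $\kappa>\frac{\ell-\gamma}2$.
\end{cor}
\begin{proof}
The solution with data \eqref{eq:step} is $u=Q+w+z[w,E]$. On $[0,T]$ we have $z[w,E]=z[w,\chi(t/T)E]$, so $|u(T,0)-\lambda^m|\les|\lambda-1|TR^{-2}$. Taking $T=cR^2$ with $c$ small gives $|u(T,0)-Q(0)|\gtrsim|\lambda-1|$. On the other hand, $\|v_0\|_{(\ell)}\les|\lambda-1|R^{\ell-\gamma}$. Choose $\lambda\ne1$ so that this is small. Then \eqref{eq:rate} forces $1\les R^{\ell-\gamma-2\kappa}$ for all large $R$.
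\end{proof}

To chain transitions together, we need to know that the radiation from each one eventually becomes small in $X$.

\begin{lem}\label{lem:dense}
Compactly supported functions are dense in $X_+$.
\end{lem}
\begin{proof}
For $z\in X_+$, dominated convergence gives $\chi(r/L)z\to z$ as $L\to\infty$. On a fixed ball, $X_\tau$ is equivalent to $L^2$ uniformly in $\tau$. If $\psi\in C_c^\infty(\R)$, then multiplication by $\psi(t/T)$ acts on $L^1_\tau L^2_x$ as convolution with $T\hat\psi(T\tau)$. It converges strongly to $\psi(0)$ as $T\to\infty$. For $|\alpha|\ge1$, the function $Z^\alpha[\chi(t/T)]$ has this form with $\psi(0)=0$. Hence $\chi(t/T)\chi(r/L)z\to\chi(r/L)z$ in $X$.
\end{proof}

\begin{thm}\label{thm:drift}
Let $d\ge11$ and $p>p_{JL}$. There is $c_*>0$ with the following property. Let $\ell<\gamma$, $\eps>0$, and let $\lambda_0=1,\lambda_1,\lambda_2,\dots$ be positive numbers with $|\lambda_{n-1}/\lambda_n-1|\le c_*$. Then there exist times $0=T_0<T_1<\cdots$ tending to infinity, and a solution on $[0,\infty)$ with smooth radial data, such that $\|u(0)-Q\|_{(\ell)}\le\eps$ and, for all $n\ge0$,
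\[
|u(t)-Q_{\lambda_n}|\le\tfrac12Q_{\lambda_n}\quad\text{for }T_n\le t\le T_{n+1},\qquad\|u(T_{n+1})-Q_{\lambda_n}\|_{L^\infty}\le2^{-n}.
\]
\end{thm}

Theorem~\ref{thm:main}(ii) follows by letting $\lambda_n$ tend to infinity, tend to zero, or accumulate at every positive number.

\begin{proof}
Write $Q_{(n)}=Q_{\lambda_n}$. We choose radii $R_1,R_2,\dots$ successively, each large in terms of all earlier choices. Constants $C_n$ may depend on $\lambda_{n-1}$ and $\lambda_n$, but not on $R_n$.

\medskip

\emph{(1) The approximate solution.} Apply Lemma~\ref{lem:step} with $\lambda=\lambda_{n-1}/\lambda_n$ and $R=R_n$. Rescale $w$ and $g$ by
\begin{equation}\label{eq:scale}
f\mapsto\lambda_n^mf(\lambda_n^2t,\lambda_nx),
\end{equation}
and rescale $E$ and $\chi(t/R_n)E$ in the same way with an extra factor $\lambda_n^2$. Call the results $w_n$, $g_n$, $E_n$ and $\tilde E_n$, and put $T_n=\lambda_n^{-2}R_n$. The map \eqref{eq:scale} is an isomorphism of $X$ and of $Y$. So $(g_n,\tilde E_n)\to0$ in $X\times Y$ as $R_n\to\infty$. Furthermore, $\cD(Q_{(n)}+w_n)=-E_n$ for $t\ge0$, and
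\begin{equation}\label{eq:early}
Q_{(n)}+w_n=Q_{(n-1)}+g_n,\qquad E_n=\tilde E_n\qquad\text{for }0\le t\le T_n.
\end{equation}
We require that $T_n$ and $R_n/\lambda_n$ increase to infinity, and that $w_1,\dots,w_{n-1}$ be supported in the box $\{|t|<T_n-1,\ r<R_n/\lambda_n\}$.

Let $a_n=Q_{(n)}+w_1+\dots+w_n$. Then $a_n=a_{n-1}+g_n$ on $[0,T_n]$. For $t\ge0$ inside the box we have $a_n=a_{n-1}$ and $E_n=0$. Off the supports of $w_1,\dots,w_{n-1}$ we have $a_n=Q_{(n)}+w_n$. By induction,
\begin{equation}\label{eq:an}
\cD(a_n)=-(E_1+\dots+E_n),\qquad t\ge0.
\end{equation}

\medskip

\emph{(2) Successive corrections.} The transitions after the $n$-th are not yet chosen, so we represent them by parameters $(b,F)$. We construct closed balls $\cU_n\subset X\times Y_+$ of radii $r_n>0$ about the origin, and continuous maps $z_n:\cU_n\to X_+$, such that
\begin{align}
\cD(a_n+b;z_n[b,F])&=E_1+\dots+E_n+F&&\text{for }t\ge0,\label{eq:i1}\\
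|a_n+b+z_n[b,F]-Q_{(n)}|&\le\tfrac12Q_{(n)}&&\text{for }t\ge T_n,\label{eq:i2}\\
z_n[b,F]&=z_{n-1}[b+g_n,F+\tilde E_n]&&\text{for }t\le T_n,\ n\ge1.\label{eq:i3}
\end{align}
Proposition~\ref{prop:fix} provides $z_0$. Suppose $z_{n-1}$ is given, and let $\eta>0$ be small depending on $n$. By Lemma~\ref{lem:dense} there is a compactly supported $\varphi\in X_+$ with $\|z_{n-1}[0,0]-\varphi\|_X\le\eta$. Take $R_n$ large and $r_n$ small. Then $\varphi=0$ for $t\ge T_n-1$, and for all $(b,F)\in\cU_n$ the functions
\[
z'=z_{n-1}[b+g_n,F+\tilde E_n],\qquad y=z'-\varphi
\]
are defined and satisfy $\|y\|_X+\|b\|_X+\|g_n\|_X\le2\eta$.

The change of background produces the error
\[
M=\cD(Q_{(n-1)}+g_n+b;y)-\cD(Q_{(n)}+w_n+b;y).
\]
It vanishes for $t\le T_n$, by \eqref{eq:early} and because $y\in X_+$. Expand its two terms by \eqref{eq:lin} around $Q_{(n-1)}$ and $Q_{(n)}$, respectively. The linear part is $J(W_{\lambda_n}-W_{\lambda_{n-1}})y$, where $W_\lambda=\lambda^2W(\lambda\,\cdot)$. Its coefficient lies in $S^{-4}$, since $\p_\lambda W_\lambda=\lambda U(\lambda\,\cdot)$. The remaining terms are covered by Lemma~\ref{lem:N} after rescaling. Hence $\|M\|_Y\le C_n\eta$.

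When the scaling is undone, $w_n+b+y$ and $M+E_n-\tilde E_n$ have norms at most $Cc_*+C_n\eta$ in $X$ and $Y$, with $C$ independent of $n$. For small $c_*$ and $\eta$, Proposition~\ref{prop:fix} thus gives $\xi\in X_+$ with
\[
\cD(Q_{(n)}+w_n+b+y;\xi)=M+E_n-\tilde E_n.
\]
The function $\xi$ is continuous in $(b,F)$ and vanishes for $t\le T_n$. Set $z_n[b,F]=z'+\xi$. Then \eqref{eq:i3} holds, and \eqref{eq:i1} follows on $[0,T_n]$ from \eqref{eq:early} and the induction hypothesis.

For $t>T_n-1$ we have $a_n=Q_{(n)}+w_n$, $a_{n-1}=Q_{(n-1)}$ and $z'=y$. Therefore
\begin{align*}
\cD(a_n+b;y+\xi)&=\cD(a_n+b;y)+M+E_n-\tilde E_n\\
&=\cD(a_{n-1}+g_n+b;z')+E_n-\tilde E_n=E_1+\dots+E_n+F.
\end{align*}
On the same time interval, $a_n+b+z_n-Q_{(n)}=w_n+b+y+\xi$. With the scaling undone, the right side has $X$ norm at most $Cc_*+C_n\eta$. Lemma~\ref{lem:decay} gives \eqref{eq:i2}.

\medskip

\emph{(3) The exact solution.} In step (2) we are free to increase $R_n$ and decrease $r_n$. We do so in such a way that
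\begin{equation}\label{eq:choice}
\|g_n\|_X+\|\tilde E_n\|_Y\le2^{-n}\min_{k<n}r_k,\qquad\|g_n(0)\|_{(\ell)}\le2^{-n}\eps.
\end{equation}
The second condition can be met since $\|g_n(0)\|_{(\ell)}\le C_nR_n^{\ell-\gamma}$. By the continuity of $z_n$ and Lemma~\ref{lem:decay}, small $r_n$ and large $R_{n+1}$ also ensure that
\begin{equation}\label{eq:late}
\|(b+z_n[b,F])(T_{n+1})\|_{L^\infty}\le2^{-n}\qquad\text{for all }(b,F)\in\cU_n.
\end{equation}
By \eqref{eq:choice}, $(b_n,F_n)=\sum_{k>n}(g_k,\tilde E_k)$ belongs to $\cU_n$. Define
\[
u=a_n+b_n+z_n[b_n,F_n]\qquad\text{on }[0,T_{n+1}].
\]
These definitions agree with each other, by \eqref{eq:early} and \eqref{eq:i3}. On $[0,T_{n+1}]$ we have $a_n+b_n=a_k+b_k$ for all $k\ge n$, and $b_k$ vanishes on any given ball once $k$ is large. So \eqref{eq:an} and \eqref{eq:early} give $\cD(a_n+b_n)=-(E_1+\dots+E_n+F_n)$ on this interval. Now \eqref{eq:i1} shows that $\cD(u)=0$.

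The data are $u(0)=Q+\sum_kg_k(0)$, a locally finite sum of smooth radial functions. The claimed bounds follow from \eqref{eq:i2}, \eqref{eq:choice} and \eqref{eq:late}. Finally, \eqref{eq:class} follows from \eqref{eq:i2} and Lemma~\ref{lem:decay}.
\end{proof}

\section{Instability below the Joseph--Lundgren exponent}\label{sec:unstable}

The last part of Theorem~\ref{thm:main} uses established methods. We find a growing mode as in Duyckaerts--Merle~\cite{DM}, and then apply Grenier's iteration~\cite{Gre}.

\begin{thm}\label{thm:unstable}
Let $d\ge3$ and $\frac{d+2}{d-2}<p<p_{JL}$. There exist $c>0$ and solutions $u_\eta$ on intervals $[0,t_\eta]$ such that $u_\eta(0)-Q\to0$ in $\cS$ as $\eta\to0$, while $\|u_\eta(t_\eta)-Q\|_{L^\infty}\ge c$.
\end{thm}
\begin{proof}
Write $\cL=\operatorname{diag}(L_+,L_-)$. We have $\langle L_-g,g\rangle=\int Q^2|\nabla(g/Q)|^2$ on $H^1$, and $Q\notin L^2$. Hence $L_-$ is nonnegative and injective, and $L_-^{1/2}H^4$ is dense in $H^1$. Since $pr^2Q^{p-1}\to pc_\infty^{p-1}>\frac{(d-2)^2}4$, the sharpness of Hardy's inequality on exterior domains shows that $L_+$ has a negative direction. The same is then true of
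\[
L_-^{1/2}L_+L_-^{1/2}=L_-^2-(p-1)L_-^{1/2}Q^{p-1}L_-^{1/2}.
\]
This operator is a relatively compact perturbation of $L_-^2$. It therefore has an eigenvalue $-a^2$ with $a>0$ and a real eigenfunction $g$. The vector $(L_-^{1/2}g,\,-a^{-1}L_+L_-^{1/2}g)$ is an eigenfunction of $-J\cL$ with eigenvalue $a$.

The positive eigenvalues of $-J\cL$ are bounded by $\|W\|_{L^\infty}$. From now on let $a$ be one that exceeds half of their supremum, with a real eigenfunction $\phi_1$. By \eqref{eq:pencil} and Lemma~\ref{lem:Fred}, $\phi_1\in\cS$, and $ka+J\cL$ is invertible on $\cS$ for $k\ge2$.

Let $\cH$ be the space with norm $\sum_{|\alpha|\le2d}\|\Gamma^\alpha v\|_{L^2}$. The group $e^{it\Delta}$ is isometric on $\cH$, and $W$ acts boundedly. As $m<\frac{d-1}2$, inequality \eqref{eq:Sob} gives $\|Q^{-1}vw\|_\cH\les\|v\|_\cH\|w\|_\cH$. So $\cN$ is analytic on a small ball in $\cH$. The equation $Pv=\cN(v)$ is locally well-posed in that ball, and $Q+v$ satisfies \eqref{eq:class}.

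Put $s=\eta e^{at}$ and $w=\sum_{k=1}^Ks^k\phi_k$. Here $\phi_k\in\cS$ is defined for $k\ge2$ by equating $(ka+J\cL)\phi_k$ to the coefficient of $s^k$ in $\cN(w)$, which only involves $\phi_1,\dots,\phi_{k-1}$. Then $\|Pw-\cN(w)\|_\cH\les_Ks^{K+1}$ for small $s$. Let $u_\eta=Q+w+z$ be the solution with $z(0)=0$. As long as $s$ and $\|z\|_\cH$ remain small,
\[
\|z(t)\|_\cH\le C_0\int_0^t\|z(t')\|_\cH\,dt'+C_Ks^{K+1},
\]
with $C_0$ independent of $K$. Choose $K\ge1$ with $(K+1)a>C_0$. Gr\"onwall's inequality and a continuity argument give $\|z\|_\cH\les s^{K+1}$ for all $s\le s_*$, where $s_*>0$ does not depend on $\eta$. Thus $u_\eta-Q=s\phi_1+O(s^2)$ in $L^\infty$. Decrease $s_*$ if necessary, and let $t_\eta$ be the time at which $s=s_*$. The claim holds with $c=\frac12s_*\|\phi_1\|_{L^\infty}$.
\end{proof}

\end{document}
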